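\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\BR{\mathbb{R}}
\newcommand\BC{\mathbb{C}}
\newcommand\CG{\mathcal{G}}
\newcommand\CL{\mathcal{L}}
\newcommand\CF{\mathcal{F}}
\newcommand\CR{\mathcal{R}}
\newcommand\CM{\mathcal{M}}
\newcommand\one{\mathbf{1}}
\newcommand\pl{\partial}
\newcommand\dd{\mathrm{d}}
\newcommand\ld{\lambda}
\newcommand\ta{\theta}
\newcommand\gm{\gamma}
\newcommand\sm{\sigma}
\newcommand\ep{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Mean Curvature Flows of Codazzi Convex Graphs}
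\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all open conditions on the slope of a graph under which the mean curvature flow in flat tori keeps the condition, exists for all time, and converges. This is done both for Lagrangians and for submanifolds of arbitrary codimension. The conditions are exactly those whose boundary in the Grassmannian satisfies the Levi-type inequality \eqref{levi}. In particular, every open graphical condition that is preserved by the flow excludes singularities. Earlier theorems of this kind treated specific conditions, such as two-convexity, each with its own monotone quantity. Here the monotone quantity is the distance to the boundary, and the required Liouville theorem comes from the action of the rotation group.
\end{abstract}

\maketitle

\section{Introduction}

Let $N>n\geq2$. Two settings are treated simultaneously in this paper.
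\begin{enumerate}
\item[(L)] $\BR^N=\BC^n$, $G=U(n)$, and $\CG$ is the Grassmannian of Lagrangian planes. All submanifolds are understood to be Lagrangian, a property that the mean curvature flow preserves \cite{Sm96,Ma17}.
\item[(R)] $G=SO(N)$, and $\CG$ is the Grassmannian of all $n$-planes in $\BR^N$.
\end{enumerate}
Submanifolds are smooth, connected, immersed and $n$-dimensional. A submanifold $L$ of $\BR^N$, or of a flat torus covered by $\BR^N$, has a Gauss map $\gm:L\to\CG$. An open pointwise condition on its tangent planes is the requirement $\gm(L)\subset U$ for an open set $U\subset\CG$.

\begin{defn}
An open set $U\subset\CG$ is called
\begin{enumerate}
\item \emph{graphical} if there is a real subspace $W\subset\BR^N$ of dimension $N-n$ with $P\cap W=0$ for all $P\in U$ (in case (L), $W$ need not be Lagrangian);
\item \emph{preserved} if, in every flat torus, a compact mean curvature flow whose Gauss image starts in $U$ keeps its Gauss image in $U$ for as long as it is smooth.
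\end{enumerate}
\end{defn}

For instance, a Lagrangian plane transverse to $i\BR^n$ is the graph of a symmetric matrix, with eigenvalues $\ld_j=\tan\ta_j$ and $|\ta_j|<\pi/2$. It is \emph{two-convex} if
\begin{equation}\label{2convex}
\ld_i+\ld_j>0\quad\text{and}\quad1+\ld_i\ld_j>0\qquad(i\neq j).
\end{equation}
Tsai, Tsui and Wang \cite{TTW} proved that a compact two-convex Lagrangian stays two-convex, flows for all time, and converges to a flat one. The purpose of this paper is to find every open graphical condition that can take the place of \eqref{2convex} in that statement.

\subsection{Codazzi Convex Conditions}

Regard $T_P\CG$ as a subspace of $\operatorname{Hom}(P,P^\perp)$, with the usual metric. A \emph{second fundamental form at $P$} is a symmetric bilinear map $h:P\times P\to P^\perp$ such that $h(v,\cdot)\in T_P\CG$ for all $v$. In case (L) this says that $h_{ijk}=\langle h(e_i,e_j),Je_k\rangle$ is totally symmetric. Here $\{e_k\}$ is an orthonormal basis of $P$. Write $h_k=h(e_k,\cdot)$, and for a function $\phi$ on $\CG$ put
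\[
\CL\phi(h)=\sum_{k=1}^n\nabla^2\phi(h_k,h_k).
\]

\begin{defn}\label{def_cc}
An open set $U\subset\CG$ is \emph{Codazzi convex} if the following holds at each $P\in\pl U$. Let $\phi$ be a smooth function near $P$ with $\phi(P)=0$, $\dd\phi(P)\neq0$ and $\{\phi>0\}\subset U$. Then every second fundamental form $h$ at $P$ satisfies
\begin{equation}\label{levi}
\dd\phi(h_1)=\dots=\dd\phi(h_n)=0\quad\Longrightarrow\quad\CL\phi(h)\leq0.
\end{equation}
\end{defn}

No regularity of $\pl U$ is assumed. The property is local and passes to finite intersections. Where $\pl U$ is smooth it is enough to test one defining function, and \eqref{levi} is an algebraic inequality analogous to Levi pseudoconvexity. The following is the main result.

\begin{thm}\label{main1}
For a graphical open set $U\subset\CG$, the following are equivalent.
\begin{enumerate}
\item[(a)] $U$ is Codazzi convex.
\item[(b)] $U$ is preserved.
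\item[(c)] For every compact submanifold $L$ of a flat torus with $\gm(L)\subset U$, the mean curvature flow of $L$ exists for all time, keeps its Gauss image in $U$, and converges smoothly and exponentially to a totally geodesic submanifold.
\end{enumerate}
The equivalence of {\rm(a)} and {\rm(b)} holds for all open sets, graphical or not.
\end{thm}

Behind it is an interior curvature estimate. Write $\BR^N=\BR^n\times W$ orthogonally, let $Q_r=B_r\times(-r^2,0]\subset\BR^n\times\BR$, and let $A$ be the second fundamental form of the flow.

\begin{thm}\label{main2}
Let $K$ be a compact subset of a graphical, Codazzi convex set $U$.
\begin{enumerate}
\item There is $C=C(K,W)$ such that every smooth mean curvature flow that is a graph over $Q_r$, with Gauss image in $K$, satisfies $|A|\leq C/r$ over $(0,0)$. In particular, ancient entire graphical flows and entire minimal graphs with Gauss image in $K$ are planes.
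\item Let $L\subset\BR^N$ be complete, with $\gm(L)\subset K$ and with $A$ and each of its derivatives bounded. Then its flow exists for all time, keeps its Gauss image in $U$, and satisfies $|A|^2\leq C'/t$, where $C'=C'(K,U,W)$.
\end{enumerate}
\end{thm}

For hypersurfaces, a slope bound alone gives such results, by Ecker and Huisken \cite{EH89}. In higher codimension it does not: the Lawson--Osserman cones are asymptotic to smooth entire minimal graphs of bounded slope \cite{DY06}. For gradient graphs a slope bound suffices when $n\leq4$ \cite{NY11}, while a non-flat graphical special Lagrangian cone was recently found for $n=5$ \cite{BOS26}.

The global existence theorems for graphs of higher codimension that we know of concern particular regions $U$. These include slope bounds \cite{W02}, geodesic balls \cite{X08}, area-decreasing maps \cite{TW04,SS24}, convex potentials \cite{SW02,CCH12,CCY13}, two-convex potentials \cite{TTW}, and most recently the almost isoclinic Lagrangians of Lee and Wang \cite{LW26}. In these works a differential inequality is found for a quantity adapted to the region, and regularity comes from a favorable multiple of $|A|^2$ in it or from a separate Bernstein theorem. Theorem \ref{main1} shows that for open graphical conditions this second step always succeeds.

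Wang \cite{W03} showed that geodesically convex sets are preserved, and this is the model for the implication (a)$\Rightarrow$(b). That the symmetry of $A$ allows one to go beyond geodesic convexity was exploited, for specific functions, in \cite{TW02,MW11,JXY13}.

\begin{rmk}
The graphical hypothesis cannot simply be dropped. The almost calibrated condition is preserved, and it allows singularities \cite{N07}. We do not treat closed conditions or Lipschitz initial data, and the non-graphical results of \cite{LW26} in odd dimensions are not covered.
\end{rmk}

The proof has four steps.
\begin{enumerate}
\item We rotate the flow by $G$ until its Gauss image first touches $\pl U$. Codazzi convexity gives an inequality at the contact points, so the distance from the Gauss image to $\pl U$ is monotone. Conversely, if \eqref{levi} fails, we construct a torus that leaves $U$.
\item The contact inequality holds for arbitrary submanifolds, and thus for polynomial perturbations of the flow. This gives a strong maximum principle, however rough $\pl U$ is.
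\item For a self-similar flow with compact Gauss image $\Gamma$, it follows that all of $\Gamma$ touches $\pl U$ as soon as one point does. We deduce that $U$ contains an orbit of the group generated by the stabilizers of the planes in $\Gamma$. If the flow is not flat, this group is transitive on the unit sphere, and $U$ cannot be graphical.
\item Dimension reduction, in the manner of Federer and White \cite{Wh97}, and White's regularity theorem \cite{Wh05} turn this into the curvature estimate.
\end{enumerate}

\subsection{Examples}

\begin{prop}\label{examples}
The following open sets are Codazzi convex.
\begin{enumerate}
\item Any set whose intersection with every sufficiently small ball is geodesically convex.
\item In case {\rm(L)}, the set $U_\Omega=\{P:P\setminus\{0\}\subset\Omega\}$, where $\Omega\subset\BC^n\setminus\{0\}$ is any pseudoconvex open set invariant under positive dilations.
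\item In case {\rm(L)}, the set $\{\sum_j\ld_j^2<3\}$.
\item In case {\rm(L)} with $n=2$, for each $\delta\in(0,1)$, the set
\[
|\ta_1+\ta_2|<\delta/2,\qquad|\ta_1-\ta_2|<\pi-2\delta-(\ta_1+\ta_2)^2/\delta .
\]
\end{enumerate}
\end{prop}

By (1), every graphical convex region gives global existence and convergence. The set in (2) is graphical when $\Omega$ misses a real $n$-plane through the origin. For $\Omega=\{\sum z_j^2\notin(-\infty,0]\}$ it is $\{1+\ld_i\ld_j>0\}$, which contains the two-convex and the area-decreasing Lagrangian planes. For $\Omega=\{\sum z_j^2\neq0\}$ it is the almost isoclinic region, which is graphical for even $n$ \cite{LW26}. The graphical sets (3) and (4) contain planes with $1+\ld_i\ld_j<0$, provided $\delta$ is small, and in (4) the product $\ld_1\ld_2$ is arbitrarily negative as $\delta\to0$. They are instances of a necessary and sufficient test, \eqref{spectral}, for smooth conditions on the eigenvalues.

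\subsection{Curved Ambient Spaces}

Let $M$ be a compact connected Riemannian $N$-manifold, which is K\"ahler--Einstein in case (L). The Grassmannian of each $T_pM$ carries the vector field
\[
\CR(P):v\longmapsto\sum_k\big(\bar R(v,e_k)e_k\big)^\perp ,
\]
where $\langle\bar R(X,Y)Y,X\rangle$ has the sign of the sectional curvature. As in Hamilton's maximum principle \cite{Ha86}, the curvature enters only through an ordinary differential equation.

\begin{thm}\label{main3}
Let $\{U_p\}_{p\in M}$ be a family of graphical, Codazzi convex sets that is invariant under parallel transport. Suppose that each $U_p$ is forward invariant under $\dot P=\CR(P)$. If the tangent planes of a compact submanifold of $M$ lie in this family, then its mean curvature flow exists for all time, and its tangent planes remain in the family.
\end{thm}

Section \ref{sec_evol} contains the weak and strong maximum principles and the necessity of \eqref{levi}. Section \ref{sec_liouville} proves the Liouville theorem. The main theorems and Proposition \ref{examples} are proved in Section \ref{sec_proofs}.

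\section{Evolution of the Gauss Map}\label{sec_evol}

The differential of $\gm$ is $A$, and its tension field is $\tau(\gm)=\nabla^\perp H$. Along a mean curvature flow in a flat space, \cite[Theorem A]{W03} gives
\begin{equation}\label{gauss}
\pl_t\gm=\tau(\gm).
\end{equation}

Give $G$ the bi-invariant Hilbert--Schmidt metric. Let $r_0$ be its injectivity radius, and write $|\sm|=\dist(\one,\sm)$. Let $G_P$ be the identity component of the stabilizer of $P$, with Lie algebra $\mathfrak g_P$. We identify $T_P\CG$ with the orthogonal complement of $\mathfrak g_P$. Two charts centered at $P$ will be used.

The first is given by the \emph{normal coordinates} $q\mapsto\exp(q)P$. The second is the \emph{graph chart}, which sends $B\in T_P\CG$ to the graph of $B$. The two agree to first order at $P$. The Christoffel symbols of the graph chart vanish at $0$, because $B\mapsto-B$ is an isometry.

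Call a map $u:P\to P^\perp$ \emph{admissible} if $Du$ takes values in $T_P\CG$. In case (L) this means that $u$ is $J$ times a gradient. In the graph chart, the Gauss map of the graph of $u$ is $Du$. Up to reparametrization, the flow is
\begin{equation}\label{graphflow}
u_t=g^{ij}u_{ij},\qquad g_{ij}=\delta_{ij}+\langle u_i,u_j\rangle .
\end{equation}
For any admissible $u$, the vector $(0,g^{ij}u_{ij})$ equals $H+X$ with $X$ tangent to the graph. Varying the Gauss map in this direction gives
\begin{equation}\label{tension}
D(g^{ij}u_{ij})=\tau(\gm)+\dd\gm(X).
\end{equation}

We will need a supply of admissible maps. Let $\nu\in T_P^*\CG$ be nonzero. For each $\xi$ in an open dense subset of $P$ there is a rank one element $B_\xi=a_\xi\langle\xi,\cdot\rangle\in T_P\CG$ with $\nu(B_\xi)=1$; in case (L), $a_\xi$ is a multiple of $J\xi$. The map $a_\xi f(\langle\xi,x\rangle)$ is admissible, with derivative $f'(\langle\xi,x\rangle)B_\xi$. The powers $\langle\xi,x\rangle^d$ span the homogeneous polynomials of degree $d$. Hence there is a linear map $I$ from polynomials to admissible polynomial maps such that
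\begin{equation}\label{rightinv}
\nu\big(DI(p)\big)=p,\quad\text{and $DI(p)$ is homogeneous of degree $d$ if $p$ is.}
\end{equation}
We apply $I$ to polynomials in $(x,t)$ by treating $t$ as a parameter.

\subsection{The Contact Inequality}

A \emph{support function} for a set $\Gamma\subset\CG$ is a smooth function $\psi$, defined near $\one\in G$, such that $\psi(\one)=0$, $\dd\psi(\one)\neq0$, and
\[
\psi(\sm)>0\quad\Longrightarrow\quad\sm\Gamma\subset U .
\]
Suppose that $P\in\Gamma\setminus U$. Then $\psi\leq0$ on $G_P$, so $\dd\psi(\one)$ vanishes on $\mathfrak g_P$. Its restriction $\nu$ to $T_P\CG$ is therefore nonzero. We call $\nu$ the \emph{conormal} at $P$.

\begin{lem}\label{contact}
Let $\psi$ be a support function for $\Gamma$, let $P\in\Gamma\setminus U$, and let $\nu$ be the conormal.
\begin{enumerate}
\item Let $c(s)$, $s\geq0$, be a smooth curve starting at $P$. If it lies in $\Gamma$, then $\nu(c'(0))\geq0$. If $\nu(c'(0))>0$, then $c(s)\in U$ for small $s>0$.
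\item Suppose that $U$ is Codazzi convex. Let $\gm$ be a smooth map from a Riemannian $n$-manifold to $\CG$, with image in $\Gamma$ and $\gm(x_0)=P$. Suppose that $\dd\gm(x_0)$ sends an orthonormal basis to $h_1,\dots,h_n$ for a second fundamental form $h$ at $P$. Then $\nu(\tau(\gm)(x_0))\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Use normal coordinates at $P$, and put $\Psi(q,q')=\psi(\exp(q)\exp(-q'))$. Since $\Psi$ vanishes on the diagonal,
\[
\Psi(q,q')=\nu(q-q')+O\big(|q-q'|(|q|+|q'|)\big).
\]
If $q'\in\Gamma$ and $\Psi(q,q')>0$, then $q\in U$. In particular $\Psi(0,q')\leq0$ for $q'\in\Gamma$. This proves (1).

For (2), use normal coordinates at $x_0$ as well, and write $\gm(x)=\ell x+\frac12\beta(x,x)+O(|x|^3)$ with $\ell$ linear. Then $\tau(\gm)(x_0)=\tr\beta$, and $\nu\circ\ell=0$ by (1). For $x\in\ker\ell$, the inequality $\Psi(0,\gm(sx))\leq0$ gives $\nu(\beta(x,x))\geq0$. So the trace of $\nu\circ\beta$ over $\ker\ell$ is nonnegative.

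Let $\ell^+:T_P\CG\to(\ker\ell)^\perp$ be a linear map that inverts $\ell$ on its image, and define
\[
\phi(q)=\Psi\big(q,\gm(\ell^+q)\big).
\]
Then $\{\phi>0\}\subset U$, $\phi(0)=0$ and $\dd\phi(0)=\nu$. For $x\perp\ker\ell$ we have $\phi(\ell x)=-\frac12\nu(\beta(x,x))+O(|x|^3)$. Hence the trace of $\nu\circ\beta$ over $(\ker\ell)^\perp$ is $-\CL\phi(h)$, which is nonnegative by \eqref{levi}.
\end{proof}

\subsection{The Distance to the Boundary}

For $U\neq\CG$, define the Lipschitz function
\[
\rho(P)=\min\{|\sm|:\sm P\notin U\}.
\]
For $c>0$, the set $\{\rho\geq c\}$ is a compact subset of $U$.

\begin{prop}\label{weak}
Let $U\neq\CG$ be Codazzi convex. Let $L_t$ be a compact flow in a flat torus, or a complete flow in $\BR^N$ along which $A$ and each of its derivatives are bounded on compact time intervals. Put $m(t)=\inf_{L_t}\rho\circ\gm$. Then $\min\{m(t),r_0\}$ is non-decreasing.
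\end{prop}

\begin{proof}
The function $m$ is locally Lipschitz. It suffices to show that $m'(t_0)\geq0$ whenever this derivative exists and $0<m(t_0)<r_0$. We may assume that the infimum at time $t_0$ is attained at a point $x_0$. Otherwise we pass to a pointed limit of the flow along a minimizing sequence. The limit still satisfies $\rho\circ\gm(\cdot,t)\geq m(t)$, and this is all that is used below.

Choose $\sm_0$ with $|\sm_0|=m(t_0)$ and $P=\sm_0\gm(x_0,t_0)\notin U$. Then $\psi(\sm)=m(t_0)-|\sm\sm_0|$ is a support function for the image of $\sm_0\gm(\cdot,t_0)$. Let $q(s)$ be the normal coordinate of $\sm_0\gm(x_0,t_0+s)$ at $P$. The rotation $\exp(-q(s))\sm_0$ sends $\gm(x_0,t_0+s)$ to $P$, so
\[
m(t_0+s)\leq|\exp(-q(s))\sm_0|=m(t_0)+s\,\nu(q'(0))+o(s)
\]
for both signs of $s$. Together with Lemma \ref{contact}(2), this gives
\begin{equation}\label{mprime}
m'(t_0)=\nu(\sm_0\,\pl_t\gm)\qquad\text{and}\qquad\nu(\sm_0\,\tau(\gm))\geq0
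\end{equation}
at $(x_0,t_0)$. Now apply \eqref{gauss}.
\end{proof}

\subsection{Necessity of Codazzi Convexity}

\begin{prop}\label{necessary}
Every preserved open set is Codazzi convex.
\end{prop}

\begin{proof}
Suppose that \eqref{levi} fails for some $P$, $\phi$ and $h$. Work in the graph chart at $P$, and put $\nu=\dd\phi(0)$. Fix $\ep>0$ with $2n\ep<\CL\phi(h)$, and let
\[
u(x)=\tfrac12h(x,x)+I\Big(\ep|x|^2-\tfrac12\nabla^2\phi\big(h(x,\cdot),h(x,\cdot)\big)\Big).
\]
Since $\nu(h_k)=0$, we have
\begin{equation}\label{germ}
\phi(Du)=\ep|x|^2+O(|x|^3),\qquad\nu(Y)=2n\ep-\CL\phi(h)<0,\quad\text{where }Y=\Delta Du(0).
\end{equation}

We first extend this germ to a periodic graph on which $\phi\geq0$. Choose a basis $\xi_1,\dots,\xi_n$ of $P$ for which the elements $B_j=B_{\xi_j}$ are defined. Let $\Xi$ be the lattice $\{x:\langle\xi_j,x\rangle\in\pi\mathbb Z\text{ for all }j\}$. Fix $\delta>0$ so that the balls of radius $2\delta$ about its points are disjoint. Let $\chi$ be a cutoff function supported in $\{|x|<2\delta\}$ and equal to $1$ on $\{|x|\leq\delta\}$. For small $r>0$, multiply $u$ by $\chi(x/r)$; in case (L), multiply its potential, normalized to vanish at $0$, instead. Extend the result periodically under $r\Xi$. This gives an admissible map $u_r$ with $|Du_r|\leq Cr$.

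Let $\tilde u$ be an admissible map with
\[
D\tilde u=Du_r+C_1r\sum_j\sin^4\big(\langle\xi_j,x\rangle/r\big)B_j .
\]
Near $0$ we have $\dd\phi(B_j)\geq\frac12$. Thus, once $C_1$ is fixed and $r$ is small,
\[
\phi(D\tilde u)\geq\phi(Du_r)+\tfrac12C_1r\sum_j\sin^4\big(\langle\xi_j,x\rangle/r\big).
\]
Within distance $\delta r$ of $r\Xi$, the first term is nonnegative by \eqref{germ}. Elsewhere it is at least $-Cr$, while the sum has a positive lower bound independent of $r$. Choosing $C_1$ large and then $r$ small, we get $\phi(D\tilde u)\geq0$ everywhere. Also $D\tilde u=O(r)$, and $D\tilde u-Du=O(|x|^4)$ at the origin.

As $D\tilde u$ is periodic, the graph of $\tilde u$ descends to a compact submanifold $L$ of a flat torus. Let $\tilde u(x,t)$ be its evolution under \eqref{graphflow}, and let $q(t)$ be the normal coordinate of the plane $D\tilde u(0,t)$. Since $D\tilde u(0,0)=0$, we have $q(0)=0$ and $q'(0)=Y$. By \eqref{germ}, $\phi$ has positive derivative along the Killing field generated by $-Y$ in a neighborhood of $P$. This neighborhood does not depend on $r$, so it contains $\gm(L)$ when $r$ is small.

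Fix a small $t>0$. Then $\phi>0$ on the Gauss image of $\exp(-q(t))L$, which therefore lies in $U$. At time $t$, the flow of this rotated submanifold has the tangent plane $P\notin U$. So $U$ is not preserved.
\end{proof}

\subsection{A Strong Maximum Principle}

\begin{prop}\label{strong}
Let $U$ be Codazzi convex. Consider a smooth mean curvature flow defined for $t\leq t_0$ near a space-time point $z_0$ at time $t_0$. Suppose that its Gauss image has a support function, and that $z_0$ belongs to $Z=\{z:\gm(z)\notin U\}$. Then:
\begin{enumerate}
\item every neighborhood of $z_0$ contains points of $Z$ with $t<t_0$;
\item if a smooth function $b$ satisfies $b(z_0)=0$ and $b\geq0$ on $Z$, then its spatial gradient vanishes at $z_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Write the flow as the graph of $u(x,t)$ over $P=\gm(z_0)$, with $z_0=(0,0)$. Let $\psi$ be the support function, and let $\nu$ be the conormal at $P$. After subtracting $|\sm|^2$ from $\psi$, we may assume that
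\begin{equation}\label{strict}
\sm\gm(z)\notin U\quad\Longrightarrow\quad\psi(\sm)\leq-|\sm|^2
\end{equation}
for $\sm$ in a compact neighborhood $\mathcal N$ of $\one$.

Let $w(x,t)$ be smooth and admissible for each $t$, with $Dw(0)=0$. Put $\gm^s=D(u+sw)$. Write $\gm^s(z)=\kappa_s(z)\gm(z)$, where $\kappa_s(z)\in G$ is the exponential of the normal coordinate of $\gm^s(z)$ at $\gm(z)$. Then
\[
a(z):=\dd\psi(\one)\big(\pl_s\kappa_s(z)|_{s=0}\big)=\nu_z(Dw(z)),
\]
where the linear form $\nu_z$ is smooth in $z$, does not depend on $w$, and equals $\nu$ at $z=0$. Finally, let $\CM[u]=D(g^{ij}u_{ij}-u_t)$, and let $\CM'$ be its linearization at $u$.

\smallskip
\emph{Step 1. If $a>0$ on $Z\setminus\{0\}$ near $0$, then $\nu(\CM'w(0))\geq0$.}

Fix a small closed backward cylinder $Q$ about $0$ on which the hypothesis holds. For small $s>0$, maximize $\psi(\sm)$ over the compact set
\[
\{(\sm,z)\in\mathcal N\times Q:\sm\gm^s(z)\notin U\},
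\]
and let $(\sm_s,z_s)$ be a maximizer. The set contains $(\one,0)$, so $\psi(\sm_s)\geq0$. By \eqref{strict}, every limit point of $(\sm_s,z_s)$ as $s\to0$ has the form $(\one,z_*)$ with $z_*\in Z$. Applying \eqref{strict} again, along the corresponding sequence,
\[
0\geq\psi\big(\sm_s\kappa_s(z_s)\big)=\psi(\sm_s)+s\,a(z_*)+o(s).
\]
Hence $a(z_*)\leq0$ and $z_*=0$. So $(\sm_s,z_s)\to(\one,0)$, and $z_s$ is not on the parabolic boundary of $Q$.

By maximality, $\sm\mapsto\psi(\sm\sm_s)-\psi(\sm_s)$ is a support function for $\sm_s\gm^s(Q)$. Pull its conormal at $\sm_s\gm^s(z_s)$ back by $\sm_s$, and call the result $\nu^s$. Then $\nu^s\to\nu$. Each time slice of $\gm^s$ is the Gauss map of a submanifold, so Lemma \ref{contact} gives, at $z_s$,
\[
\nu^s\circ\dd_x\gm^s=0,\qquad\nu^s(\pl_t\gm^s)\leq0,\qquad\nu^s(\tau(\gm^s))\geq0 .
\]
By \eqref{tension}, $\nu^s(\CM[u+sw](z_s))\geq0$. Since $\CM[u]\equiv0$, we may divide by $s$ and let $s\to0$. This proves Step 1.

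\smallskip
\emph{Step 2. The choice of $w$.}

Write $|z|^2=|x|^2+t^2$. Let $p$ be a smooth function with $p(0)=0$ and $p\geq|z|^2$ on $Z$ near $0$. Let $p_1$ and $p_2$ be the linear and quadratic terms of its Taylor series in $z$, and let $e_2$ be the quadratic term of $(\nu_z-\nu)(DI(p_1))$. Take
\[
w=I(p_1+p_2-e_2).
\]
By \eqref{rightinv}, $Dw(0)=0$ and $a=p+O(|z|^3)$, so Step 1 applies.

Since $Du(0)=Dw(0)=0$, the value $\CM'w(0)$ is $(\Delta-\pl_t)Dw(0)$ plus a linear expression in $D^2w(0)$. Both $D^2w(0)$ and $\Delta e_2$ depend on $p$ only through its spatial gradient $Dp(0)$. Therefore
\begin{equation}\label{hopf}
(\Delta-\pl_t)p(0)\geq-C|Dp(0)|,
\end{equation}
with $C$ independent of $p$. If (1) fails, take $p=kt+|z|^2$. If (2) fails, take $p=b-kb^2+|z|^2$. In both cases $Dp(0)$ does not depend on $k$, and \eqref{hopf} is violated for large $k$.
\end{proof}

\section{A Liouville Theorem}\label{sec_liouville}

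\subsection{Flows with Compact Gauss Image}

Call $U$ \emph{exceptional} if it contains a whole orbit of one of the following groups:
\begin{itemize}
\item $SU(n)$, in case (L);
\item $SO(N)$, in case (R);
\item one of the two normal subgroups $SU(2)\subset SO(4)$, in case (R) with $(n,N)=(2,4)$.
\end{itemize}
Each of these groups is transitive on the unit sphere of $\BR^N$, so it moves any plane to one that meets $W$. Thus \emph{a graphical set is never exceptional}. The almost calibrated condition and the symplectic condition for surfaces in $\BR^4$ are exceptional.

A function on $\BR^n\times(-\infty,0]$ is \emph{homogeneous} if $u(\ld x,\ld^2t)=\ld u(x,t)$ for all $\ld>0$.

\begin{thm}\label{rigid}
Let $U$ be Codazzi convex and not exceptional. Consider either
\begin{enumerate}
\item a connected minimal submanifold of $\BR^N$, not necessarily complete; or
\item the graph of a homogeneous $u$ that is smooth and solves \eqref{graphflow} on the complement of $V\times\{0\}$ in $\BR^n\times(-\infty,0]$, where $V$ is a linear subspace.
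\end{enumerate}
If the Gauss image $\Gamma$ is a compact subset of $U$, then $A\equiv0$.
\end{thm}

\begin{proof}
In case (1), view the submanifold as a static flow. The set $E=\{\sm\in G:\sm\Gamma\not\subset U\}$ is closed and nonempty, and it does not contain $\one$. Put $d=\dist(\cdot,E)$.

Let $c\in G$ satisfy $0<d(c)<r_0$, and let $\sm_0\in E$ be a nearest point. Then $\psi(\sm)=d(c)-\dist(c,\sm\sm_0)$ is a support function for $\sm_0\Gamma$. The set $Z=\{z:\sm_0\gm(z)\notin U\}$ is nonempty and relatively closed. We claim that it is everything, by applying Proposition \ref{strong} to the flow rotated by $\sm_0$.

In case (1), $Z$ does not depend on time. If it is a proper subset, then by connectedness some coordinate ball in its complement touches it. A defining function of this ball contradicts Proposition \ref{strong}(2). In case (2), $Z$ is invariant under parabolic dilations, so it meets $\{t=-1\}$ by Proposition \ref{strong}(1). If it does not contain this slice, take a ball $\{b<0\}$ of the slice that lies in the complement of $Z$ and touches $Z$. The function $b(x/\sqrt{-t})$ then contradicts Proposition \ref{strong}(2). So $Z$ contains $\{t<0\}$, and the claim follows since $Z$ is closed.

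Thus $\sm_0P\notin U$, and hence $\sm_0G_P\subset E$, for \emph{every} $P\in\Gamma$. It follows that
\[
d(c\kappa)\leq\dist(c\kappa,\sm_0\kappa)=d(c)\qquad\text{for }\kappa\in G_P,\ P\in\Gamma .
\]
If $d(c\kappa)>0$, the same inequality for $c\kappa$ and $\kappa^{-1}$ gives equality. Since $G_P$ is connected and $d$ is continuous, $d(c\kappa)=d(c)$ for all $\kappa\in G_P$.

Let $G'$ be the connected Lie subgroup generated by the groups $G_P$, $P\in\Gamma$. Fix $0<\delta<\min\{d(\one),r_0\}$. We have shown that $\{d=\delta\}$ is invariant under right multiplication by $G'$. It does not contain $\one$, so it is disjoint from $G'$. By connectedness $d>\delta$ on $G'$. That is,
\[
G'\,\Gamma\subset U .
\]

Suppose that the groups $G_P$, $P\in\Gamma$, are not all equal. Then the Lie algebra of $G'$ strictly contains $\mathfrak g_P$. In case (L) it lies in $\mathfrak{su}(n)$. The quotient $\mathfrak{su}(n)/\mathfrak{so}(n)$ is the space of traceless symmetric matrices, which is irreducible under $SO(n)$, so $G'=SU(n)$. In case (R), $\mathfrak{so}(N)/\mathfrak g_P=\BR^n\otimes\BR^{N-n}$ is irreducible under $SO(n)\times SO(N-n)$ unless $(n,N)=(2,4)$, so $G'=SO(N)$. For $(n,N)=(2,4)$ the quotient is the sum of two inequivalent irreducible planes, one in each ideal $\mathfrak{su}(2)$, and $G'$ contains one of the normal subgroups $SU(2)$. In every case $U$ is exceptional, contrary to the hypothesis.

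So $G_P$ fixes $\Gamma$ pointwise, for each $P\in\Gamma$. At a point with tangent plane $P$, each $A(e_k,\cdot)$ is therefore a $G_P$-invariant element of $T_P\CG$. In case (R) the only such element is $0$. In case (L) we get $h_{ijk}=c_k\delta_{ij}$. Taking $i\neq k$ gives $c_k=h_{iik}=h_{iki}=0$.
\end{proof}

The passage from the groups $G_P$ to the group they generate is in the spirit of Bony's propagation of maxima \cite{B69}.

\begin{rmk}
Theorem \ref{rigid} does not require $U$ to be graphical. It is a spherical Bernstein theorem (compare \cite{FC80}): a minimal cone over a closed submanifold of the sphere is flat if its Gauss image lies in a non-exceptional preserved open set. It also applies to $\{z^3+w^3=1\}\times\BR^{n-2}\subset\BC^2\times\BR^{N-4}$. The Gauss image here consists of all products of a complex line with $\BR^{n-2}$. So in case (R) with $(n,N)\neq(2,4)$, no proper open set containing these planes is preserved. In particular, there is no preserved ``almost associative'' or ``almost Cayley'' condition.
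\end{rmk}

\subsection{Limits of Graphical Flows}

For the rest of this section, $K$ is a compact subset of a graphical, Codazzi convex set, and $\BR^N=\BR^n\times W$. A \emph{$K$-solution} is a smooth $W$-valued solution of \eqref{graphflow} whose graph has Gauss image in $K$. It satisfies $|Du|\leq\Lambda$ and $(1+\Lambda^2)^{-1}\leq(g^{ij})\leq1$ for some $\Lambda=\Lambda(K,W)>0$. The facts in this subsection are standard, and they use only this bound.

First, at interior points,
\begin{equation}\label{holder}
|u(x_0,t)-u(x_0,s)|\leq C|t-s|^{1/2}.
\end{equation}
Indeed, for a unit vector $e$, the function $\langle e,u\rangle-\Lambda\ep^{-1}(|x-x_0|^2+2nt)$ is a subsolution for $\pl_t-g^{ij}\pl_i\pl_j$. At each time its maximum over $\{|x-x_0|\leq2\ep\}$ is attained in the interior, so this maximum does not increase. Taking $\ep=|t-s|^{1/2}$ gives \eqref{holder}.

Next, recall the local form of Huisken's monotonicity formula \cite{Hu90,E04}. Let $X$ be the position vector, let $\Phi=(4\pi|t|)^{-n/2}e^{-|X|^2/4|t|}$, and let $\varphi_R=\big(1-R^{-2}(|X|^2+2nt)\big)_+^3$. For $t<0$,
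\begin{equation}\label{huisken}
\frac{\dd}{\dd t}\int\varphi_R\Phi\leq-\int\Big|H+\frac{X^\perp}{2|t|}\Big|^2\varphi_R\Phi .
\end{equation}
White's theorem \cite{Wh05} gives $\eta=\eta(n,N)>0$ with the following property. A smooth proper flow in an open set, whose Gaussian density ratios are at most $1+\eta$, satisfies uniform interior bounds on $A$ and on its derivatives, up to the final time.

\begin{lem}\label{epsreg}
There is $\ep_0>0$ such that the following holds. If a $K$-solution on $Q_1$ is within $\ep_0$ of a time-independent affine function, then $|A|\leq1$ on $Q_{1/2}$, and all its derivatives are uniformly bounded on $Q_{1/4}$.
\end{lem}

\begin{proof}
It suffices to show that if $K$-solutions $u_j$ converge uniformly on $Q_1$ to an affine function $\ell(x)$, then a subsequence converges smoothly on $Q_{1/2}$. Let $\zeta$ be the vector of affine coordinates normal to the graph of $\ell$. Along the flows, $(\pl_t-\Delta)|\zeta|^2=-2|\nabla\zeta|^2$. Integrating against a cutoff function shows that $Du_j\to D\ell$ in $L^2_{\rm loc}$. After passing to a subsequence, the area measures converge to that of the plane for almost every $t$.

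Center \eqref{huisken} at points over $Q_{3/4}$, with $R$ small and fixed. Integrate it from such a time, chosen so that the elapsed time is a small multiple of $R^2$. For large $j$, this shows that the flows restricted to balls of a fixed small radius have density ratios at most $1+\eta$. White's theorem finishes the proof.
\end{proof}

Let $\CF$ be the set of functions on $\BR^n\times(-\infty,0]$ that are locally uniform limits of $K$-solutions defined on $Q_{R_j}$, with $R_j\to\infty$. For $z=(x_0,t_0)$ with $t_0\leq0$, put
\[
u_{z,r}(x,t)=r^{-1}\big(u(x_0+rx,t_0+r^2t)-u(z)\big).
\]
The class $\CF$ is closed under these rescalings and under locally uniform limits. By \eqref{holder} it is compact up to additive constants.

\begin{lem}\label{homog}
For $u\in\CF$, every subsequential limit of $u_{z,r}$, as $r\to0$ or as $r\to\infty$, is homogeneous.
\end{lem}

\begin{proof}
We may assume that $z=0$ and $u(0)=0$. Put $\mathcal Du=2tu_t+Du\cdot x-u$. On a $K$-solution,
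\[
H+\frac{X^\perp}{2|t|}=-\frac1{2|t|}(0,\mathcal Du)^\perp ,
\]
and $|(0,y)^\perp|\geq c|y|$. Apply \eqref{huisken} on $[-R^2,0)$ to $K$-solutions that approximate $u$ and vanish at the origin. The initial value of $\int\varphi_R\Phi$ is bounded in terms of $\Lambda$, and $|X|^2\leq C(|x|^2+|t|)$ by \eqref{holder}. The operator $\mathcal D$ is linear, so the estimate passes to the limit by weak lower semicontinuity. Letting $R\to\infty$, we get
\[
\int_{-\infty}^0\int_{\BR^n}|\mathcal Du|^2\,|t|^{-2-n/2}e^{-C|x|^2/|t|}\,\dd x\,\dd t<\infty .
\]
This integral is scale invariant. Hence $\mathcal Du_{0,r}\to0$ in $L^2_{\rm loc}(\{t<0\})$ as $r\to0$ and as $r\to\infty$. Any limit is annihilated by $\mathcal D$, and so it is homogeneous.
\end{proof}

\subsection{Dimension Reduction}

\begin{thm}\label{liouville}
Every $u\in\CF$ is affine and independent of time.
\end{thm}

\begin{proof}
We first show that every homogeneous $u\in\CF$ is \emph{linear}, meaning that $u=Bx$. Let $V(u)$ be the space of $v\in\BR^n$ for which the distribution $\pl_vu$ is constant. Put $k(u)=\dim V(u)+1$ if $u$ is independent of time, and $k(u)=\dim V(u)$ otherwise. Suppose that there are homogeneous elements of $\CF$ that are not linear. Choose one with $k(u)$ maximal, and write $V=V(u)$.

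For $z=(x_0,t_0)$, let $u'$ be a subsequential limit of $u_{z,r}$ as $r\to0$. It is homogeneous by Lemma \ref{homog}. Moreover $V(u')\supset V$, and $u'$ is independent of time if $u$ is. The homogeneity of $u$ reads
\[
u_{z,r}\Big(\ld x+\frac{\ld-1}{r}x_0,\ \ld^2t+\frac{\ld^2-1}{r^2}t_0\Big)=\ld\,u_{z,r}(x,t)+\frac{\ld-1}{r}u(z).
\]
If $t_0=0$, the choice $\ld=1+sr$ shows that $x_0\in V(u')$. If $t_0<0$, the choice $\ld=1+sr^2$, $s>0$, shows that $u'$ is independent of time. Thus $k(u')>k(u)$ in each of the following situations:
\begin{itemize}
\item $t_0=0$ and $x_0\notin V$;
\item $t_0<0$ and $u$ depends on time.
\end{itemize}
At such points $u'$ is linear. Lemma \ref{epsreg}, applied to the approximating solutions, shows that $u$ is a $K$-solution in a backward cylinder about $z$.

Suppose that $u$ depends on time. Then $u(\cdot,-1)$ is smooth, and by homogeneity $u$ is a $K$-solution on the complement of $V\times\{0\}$. Its Gauss image is the image of the compact set $\{x\perp V,\ t\leq0,\ |x|^2-t=1\}$. Theorem \ref{rigid}(2) gives $A\equiv0$. Then $u_t=0$, a contradiction.

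So $u$ is independent of time, and its graph over $\BR^n\setminus V$ is smooth and minimal. Each component of this graph has compact Gauss image, and is flat by Theorem \ref{rigid}(1). Since $u$ is not linear, $V$ must be a hyperplane, say $\{x_1=0\}$, and $u=Bx+e|x_1|$ with $e\neq0$. Let $u_j\to u$ be $K$-solutions, and consider
\[
f_j=\langle e,u_j-Bx\rangle-C_1x_1^2+|x|^2-t .
\]
For a large constant $C_1$, we have $(\pl_t-g^{ab}\pl_a\pl_b)f_j>0$. On the other hand, the limit of $f_j$ has a strict minimum at the origin in a small cylinder $\overline{Q_\delta}$. For large $j$, the minimum of $f_j$ is therefore attained off the parabolic boundary, which is impossible. Hence all homogeneous elements of $\CF$ are linear.

Now let $u\in\CF$ be arbitrary. Along a sequence $r_i\to\infty$, the rescalings $u_{0,r_i}$ converge to a homogeneous, hence linear, function. By Lemma \ref{epsreg}, $u$ is a $K$-solution with $|A|\leq1/r_i$ on $Q_{r_i/4}$ for large $i$. So $A\equiv0$, and the theorem follows.
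\end{proof}

\section{Proof of the Main Theorems}\label{sec_proofs}

Propositions \ref{weak} and \ref{necessary} show that (a) and (b) of Theorem \ref{main1} are equivalent for every open set, and (c) clearly implies (b). We now assume that $U$ is graphical and Codazzi convex, and prove Theorem \ref{main2} and (c).

\subsection{The Curvature Estimate}

By scaling, take $r=1$ in Theorem \ref{main2}(1). Suppose that there are $K$-solutions $u_j$ on $Q_1$ with $\alpha_j=|A|(0,0)\to\infty$. Put $r_j=\alpha_j^{-1/2}$. The rescalings $(u_j)_{0,r_j}$ are $K$-solutions on $Q_{1/r_j}$, and their curvature at the origin is $\alpha_j^{1/2}\to\infty$. A subsequence converges to an element of $\CF$, which is affine and independent of time by Theorem \ref{liouville}. This contradicts Lemma \ref{epsreg}.

\subsection{Long-time Existence}\label{sec_long}

A complete submanifold of $\BR^N$ whose Gauss image lies in a compact subset of $U$ is an entire graph over $\BR^n$. Indeed, its projection to $\BR^n$ is a local diffeomorphism whose differential has uniformly bounded inverse, and is thus a covering map.

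Let $L$ be as in Theorem \ref{main2}(2), or let it be the universal cover of a compact submanifold as in (c). Then $L$ is the graph of a function all of whose derivatives of positive order are bounded. By standard parabolic theory, \eqref{graphflow} has a short-time solution in this class, which continues for as long as $Du$ and $A$ stay bounded. By Proposition \ref{weak}, the Gauss image stays in the compact set
\[
K'=\big\{\rho\geq\min\{m(0),r_0\}\big\}\subset U .
\]
So $Du$ stays bounded. Theorem \ref{main2}(1), applied to $K'$ with $r=\sqrt t$, gives $|A|^2\leq C'/t$. The flow therefore exists for all time. This completes the proof of Theorem \ref{main2}.

\subsection{Convergence}

In the compact case, the deck transformations act on the graph by translations that do not depend on $t$, and they project to a lattice in $\BR^n$. Thus $u(x,t)=Bx+v(x,t)$, where $B$ is constant and $v$ is periodic. Each component of $v$ solves the uniformly parabolic equation $v_t=g^{ij}v_{ij}$ on a torus. Its maximum does not increase and its minimum does not decrease. By the Krylov--Safonov Harnack inequality \cite{K87}, its oscillation decreases by a fixed factor in each unit of time. So $v$ converges exponentially to a constant.

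The curvature estimate bounds all derivatives of $v$ for $t\geq1$. By interpolation they decay exponentially, and so do $H$ and its derivatives. Hence the immersions converge smoothly and exponentially to a totally geodesic one. Theorem \ref{main1} is proved.

\subsection{About Theorem \ref{main3}}

Define $\rho$ in each tangent space, using $SO(T_pM)$ or $U(T_pM)$. It is invariant under parallel transport. Let $m$, $x_0$, $t_0$, $\sm_0$ and $P$ be as in the proof of Proposition \ref{weak}. Trivialize the pull-back of $TM$ near $(x_0,t_0)$ by parallel transport, first along the geodesics of $L_{t_0}$ issuing from $x_0$, and then in time. In this trivialization the family $\{U_p\}$ is a fixed set $U$, and $\gm$ is a map to $\CG$. At $(x_0,t_0)$ we have $\dd\gm=A$ and $\tau(\gm)=\tr\nabla A$. The Codazzi equation gives, as in \cite[Section 5]{W03},
\[
\pl_t\gm=\tau(\gm)+\CR(\gm).
\]

Lemma \ref{contact} applies to this map, so \eqref{mprime} still holds. We also have $\nu(\CR(P))\geq0$. Otherwise, by Lemma \ref{contact}(1), the backward trajectory of $\CR$ from $P\notin U$ would enter $U$, against forward invariance. Since $|\dd\psi|=1$ and $|\sm_0\CR(\gm)-\CR(\sm_0\gm)|\leq C|\sm_0|$, we obtain
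\[
m'(t_0)\geq\nu(\sm_0\CR(\gm))\geq-Cm(t_0).
\]
Thus $m(t)\geq e^{-Ct}\min\{m(0),r_0\}$, and the family is preserved.

Suppose that the maximal existence time is finite. Then $\rho\circ\gm\geq c>0$ throughout, and $|A|$ is unbounded. Rescale at points where $|A|$ attains its maximum over all earlier times. A subsequence converges to a complete, connected, non-flat ancient flow in some $T_pM$, with Gauss image in $\{\rho\geq c\}\subset U_p$. By the first paragraph of Section \ref{sec_long}, it is an entire graph. This contradicts Theorem \ref{main2}(1).

\subsection{About Proposition \ref{examples}}

If \eqref{levi} fails, then some $B=h_k$ has $\dd\phi(B)=0$ and $\nabla^2\phi(B,B)>0$. A short geodesic $\exp(sB)P$, $|s|\leq s_0$, then lies in $\{\phi>0\}\subset U$ except at its midpoint $P\notin U$. This proves (1).

For (2), we use an argument of the type familiar from Bochner's tube theorem. Let $\delta_\Omega$ be the distance to $\BC^n\setminus\Omega$, so that $-\log\delta_\Omega$ is plurisubharmonic. Put
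\[
f(P)=\min\{\log\delta_\Omega(v):v\in P,\ |v|=1\}.
\]
This function is continuous on $U_\Omega$ and tends to $-\infty$ at $\pl U_\Omega$. A geodesic in $U_\Omega$ has the form $e^{iyS}P_0$, where $S$ is a symmetric endomorphism of $P_0$, extended complex linearly. Since $e^{xS}$ preserves $P_0$ for real $x$,
\[
f(e^{iyS}P_0)=\min_{v\in P_0,\ |v|=1}\Big(\log\delta_\Omega\big(e^{(x+iy)S}v\big)-\log\big|e^{xS}v\big|\Big).
\]
The function $\log|e^{xS}v|$ is convex in $x$, so the right hand side is superharmonic in $x+iy$. It does not depend on $x$, so $f$ is concave along geodesics in $U_\Omega$.

Suppose now that \eqref{levi} fails for $U_\Omega$. Take $B$ as above and $Y\in T_P\CG$ with $\dd\phi(Y)>0$. For small $\ep>0$, the geodesics $\exp(\ep Y)\exp(sB)P$, $|s|\leq s_0$, lie in $U_\Omega$. As $\ep\to0$, $f$ stays bounded at their endpoints and tends to $-\infty$ at their midpoints. This contradicts concavity and proves (2). The two instances in the introduction follow from the fact that $\sum z_j^2$ restricts to $\sum e^{2i\ta_j}x_j^2$ in a suitable orthonormal basis of a Lagrangian plane.

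For (3) and (4), let $F$ be a smooth symmetric function of $\ta_1,\dots,\ta_n$, viewed as a function on $\CG$. Put $\Theta=\operatorname{diag}(\ta_j)$, and let $S$ be a real symmetric matrix. Along the geodesic $e^{i\Theta}e^{isS}\BR^n$, the numbers $e^{2i\ta_j(s)}$ are the eigenvalues of $e^{i\Theta}e^{2isS}e^{i\Theta}$. When the angles are distinct, second order perturbation theory gives $\ta_j'(0)=S_{jj}$ and $\ta_j''(0)=2\sum_{k\neq j}\cot(\ta_j-\ta_k)S_{jk}^2$. Put
\[
c_{ij}=(F_i-F_j)\cot(\ta_i-\ta_j),
\]
extended by continuity to $\ta_i=\ta_j$. Summing over $S=h_k$, and using the symmetry of $h$, we find
\[
\CL F(h)=\sum_k\Big(\sum_{i,j}F_{ij}h_{iik}h_{jjk}+2\sum_{i\neq k}c_{ik}h_{iik}^2\Big)+2\sum_{i<j<k}(c_{ij}+c_{jk}+c_{ki})h_{ijk}^2 .
\]
Also $\dd F(h_k)=\sum_iF_ih_{iik}$. The components of $h$ appearing here are independent. Hence, at a point where $F=0$ and $\dd F\neq0$, the set $\{F<0\}$ satisfies Definition \ref{def_cc} if and only if
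\begin{equation}\label{spectral}
\begin{aligned}
c_{ij}+c_{jk}+c_{ki}&\geq0&&\text{for all distinct }i,j,k,\\
\sum_{i,j}F_{ij}\xi_i\xi_j+2\sum_{i\neq k}c_{ik}\xi_i^2&\geq0&&\text{for all $k$ and all $\xi$ with }\sum_iF_i\xi_i=0 .
\end{aligned}
\end{equation}

For (3), take $F=\frac12(\sum\ld_j^2-3)$. Then $(F_{ij})$ is diagonal, and
\[
F_{ii}=(1+\ld_i^2)(1+3\ld_i^2),\qquad c_{ij}=(1+\ld_i^2+\ld_i\ld_j+\ld_j^2)(1+\ld_i\ld_j).
\]
On $\{F=0\}$, the number $c_{ij}$ is negative only if $s=-\ld_i\ld_j\in(1,\frac32]$. In that case
\[
-c_{ij}\leq(4-s)(s-1)\leq\tfrac12+\tfrac13s^2\leq\tfrac12+\min\{\ld_i^2,\ld_j^2\},
\]
where the middle inequality is $(3-2s)(9-4s)\geq0$. Hence $F_{ii}+2c_{ik}\geq0$. Among any three eigenvalues there are two, say $\ld_j$ and $\ld_k$, with nonnegative product. Then $c_{jk}\geq1+\ld_j^2+\ld_k^2\geq-c_{ij}-c_{ki}$. So \eqref{spectral} holds.

For (4), the closure of the set lies in $\{|\ta_1|,|\ta_2|<\pi/2\}$, and it is enough to check each face. On the faces $|\ta_1+\ta_2|=\delta/2$, all terms in \eqref{spectral} vanish. On the remaining face, take $\ta_1>\ta_2$ and
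\[
F=\ta_1-\ta_2-\pi+2\delta+(\ta_1+\ta_2)^2/\delta .
\]
With $p=2(\ta_1+\ta_2)/\delta\in[-1,1]$, we may take $\xi=(1-p,1+p)$. Then $\sum F_{ij}\xi_i\xi_j=8/\delta$, while $\xi_i^2\leq4$ and $c_{12}=2\cot(\ta_1-\ta_2)\geq-1/\delta$. So \eqref{spectral} holds, and Proposition \ref{examples} is proved.

\begin{thebibliography}{99}

\bibitem{BOS26} A.~Bhattacharya, G.~Orriols and A.~Skorobogatova, \emph{Sharp partial regularity of Hamiltonian stationary and special Lagrangian graphs}, arXiv:2608.27324.

\bibitem{B69} J.-M.~Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969).

\bibitem{CCH12} A.~Chau, J.~Chen and W.~He, \emph{Lagrangian mean curvature flow for entire Lipschitz graphs}, Calc. Var. Partial Differential Equations \textbf{44} (2012).

\bibitem{CCY13} A.~Chau, J.~Chen and Y.~Yuan, \emph{Lagrangian mean curvature flow for entire Lipschitz graphs II}, Math. Ann. \textbf{357} (2013).

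\bibitem{DY06} W.~Ding and Y.~Yuan, \emph{Resolving the singularities of the minimal Hopf cones}, J. Partial Differential Equations \textbf{19} (2006).

\bibitem{E04} K.~Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

\bibitem{EH89} K.~Ecker and G.~Huisken, \emph{Mean curvature evolution of entire graphs}, Ann. of Math. \textbf{130} (1989).

\bibitem{FC80} D.~Fischer-Colbrie, \emph{Some rigidity theorems for minimal submanifolds of the sphere}, Acta Math. \textbf{145} (1980).

\bibitem{Ha86} R.~Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. \textbf{24} (1986).

\bibitem{Hu90} G.~Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. \textbf{31} (1990).

\bibitem{JXY13} J.~Jost, Y.~L.~Xin and L.~Yang, \emph{The Gauss image of entire graphs of higher codimension and Bernstein type theorems}, Calc. Var. Partial Differential Equations \textbf{47} (2013).

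\bibitem{K87} N.~V.~Krylov, \emph{Nonlinear elliptic and parabolic equations of the second order}, Reidel, 1987.

\bibitem{LW26} T.-K.~Lee and M.-T.~Wang, \emph{Almost isoclinic Lagrangian mean curvature flow}, arXiv:2611.36660.

\bibitem{Ma17} J.~M.~S.~Ma, \emph{Parabolic Omori--Yau maximum principle for mean curvature flow and some applications}, arXiv:1701.02004.

\bibitem{MW11} I.~Medo\v{s} and M.-T.~Wang, \emph{Deforming symplectomorphisms of complex projective spaces by the mean curvature flow}, J. Differential Geom. \textbf{87} (2011).

\bibitem{N07} A.~Neves, \emph{Singularities of Lagrangian mean curvature flow: zero-Maslov class case}, Invent. Math. \textbf{168} (2007).

\bibitem{NY11} T.~A.~Nguyen and Y.~Yuan, \emph{A priori estimates for Lagrangian mean curvature flows}, Int. Math. Res. Not. (2011).

\bibitem{SS24} A.~Savas-Halilaj and K.~Smoczyk, \emph{Codimension two mean curvature flow of entire graphs}, arXiv:2403.10739.

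\bibitem{Sm96} K.~Smoczyk, \emph{A canonical way to deform a Lagrangian submanifold}, arXiv:dg-ga/9605005.

\bibitem{SW02} K.~Smoczyk and M.-T.~Wang, \emph{Mean curvature flows of Lagrangian submanifolds with convex potentials}, J. Differential Geom. \textbf{62} (2002).

\bibitem{TTW} C.-J.~Tsai, M.-P.~Tsui and M.-T.~Wang, \emph{Mean curvature flows of two-convex Lagrangians}, J. Differential Geom. \textbf{128} (2024).

\bibitem{TW02} M.-P.~Tsui and M.-T.~Wang, \emph{A Bernstein type result for special Lagrangian submanifolds}, Math. Res. Lett. \textbf{9} (2002).

\bibitem{TW04} M.-P.~Tsui and M.-T.~Wang, \emph{Mean curvature flows and isotopy of maps between spheres}, Comm. Pure Appl. Math. \textbf{57} (2004).

\bibitem{W02} M.-T.~Wang, \emph{Long-time existence and convergence of graphic mean curvature flow in arbitrary codimension}, Invent. Math. \textbf{148} (2002).

\bibitem{W03} M.-T.~Wang, \emph{Gauss maps of the mean curvature flow}, Math. Res. Lett. \textbf{10} (2003).

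\bibitem{Wh97} B.~White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. \textbf{488} (1997).

\bibitem{Wh05} B.~White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. \textbf{161} (2005).

\bibitem{X08} Y.~L.~Xin, \emph{Mean curvature flow with convex Gauss image}, Chin. Ann. Math. Ser. B \textbf{29} (2008).

\end{thebibliography}

\end{document}
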